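\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\rk}{{\rm rk}\,}
\newcommand{\id}{{\rm id}}
\newcommand{\db}{\bar\partial}
\newcommand{\ol}{\overline}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\begin{document}
\title{Teichm\"uller curves with trace field of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
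Consider a Teichm\"uller curve generated by a quadratic differential of genus $h$ with $n$ zeros and any number of simple poles. We show that if its trace field has degree at least $50(h+n)$, then the canonical double cover is a translation cover of an affine image of a regular polygon surface. No primitivity is assumed.
\newline
In particular the trace fields of these curves are cyclotomic, as conjectured by M\"oller.
\end{abstract}
\maketitle

\section*{Introduction}

A Riemann surface $X$ with a holomorphic one-form $\omega$ is a Veech surface if its stabilizer in $\SL_2(\RR)$ is a lattice. Its orbit then projects to an algebraic curve in moduli space, a Teichm\"uller curve. The traces of the lattice generate a number field $K$, whose degree we denote by $r$. The case $r=1$ is that of torus covers. For $r=2$ there are infinitely many primitive examples in several genera (\cite{Ca04}, \cite{McM03}, \cite{EMMW20}). For $r\geq 3$ the known primitive examples are two sporadic ones (\cite{Vo96}, \cite{KeSm00}) and members of the family of Bouw and M\"oller (\cite{BoMo10}), which contains Veech's regular polygons (\cite{Ve89}). One would like to know whether there are others.

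The following has been proved so far. M\"oller (\cite{Mo08}) showed that $\Omega M_g(g-1,g-1)^{\rm hyp}$ contains only finitely many Teichm\"uller curves that are algebraically primitive, i.e.\ have $r=g$. He found their trace fields to be cyclotomic and suggested that this holds in general. Further finiteness theorems (\cite{BaMo12}, \cite{MaWr15}, \cite{BHM16}, \cite{Ap18}) led to that of Eskin, Filip and Wright (\cite{EFW18}): each genus has only finitely many Teichm\"uller curves with $r\geq 3$. Their theorem does not identify the curves. Lists are known in genus two (\cite{McM05}, \cite{McM06}). After Winsor (\cite{Wi22}) had treated $\Omega M_3(2,2)^{\rm hyp}$, Lee (\cite{Le26a}, \cite{Le26b}) recently proved that the algebraically primitive curves in $\Omega M_g(g-1,g-1)^{\rm hyp}$ for $g\geq 3$ and in $\Omega M_g(2g-2)^{\rm hyp}$ for $g\geq 5$ come from regular polygons.

In these two components $\omega^2$ descends to a quadratic differential of genus $h=0$ with $n=1$ zero, and the arguments of M\"oller and Lee need the largest possible value of $r$. Here we allow arbitrary $h$ and $n$. We replace algebraic primitivity by a lower bound on $r$ that does not grow with the number of poles, and hence with the genus of $X$. Let $\Pi_\ell$ be the regular $\ell$-gon surface for even $\ell$ and the double regular $\ell$-gon surface for odd $\ell$.

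\medskip
{\bf Theorem \ref{main}:} Let $(X,\omega)$ be the canonical double cover of a quadratic differential of genus $h$ with $n$ zeros and any number of simple poles. If $(X,\omega)$ is a Veech surface with $r\geq 50(h+n)$, then it is a translation cover of a surface in the $\GL_2^+(\RR)$-orbit of some $\Pi_\ell$.
\medskip

The theorem concerns all Veech surfaces with an involution that negates $\omega$. For instance, a hyperelliptic Veech surface with at most $n$ zeros and $r\geq 50n$ covers a regular polygon surface, whatever its genus and the orders of its zeros. We have not optimized the constant, but the bound has to grow linearly in $h$. Indeed, the Bouw--M\"oller surfaces attached to two distinct odd primes are primitive and have $n=1$ and $r=h$ (compare \cite{Wr13}).

In contrast to \cite{Mo08}, \cite{Le26a} and \cite{Le26b} we do not use the arithmetic of the cusps. We work near a general fibre and solve differential equations. The steps are as follows.
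\begin{itemize}
\item[i)] Each embedding of $K$ gives an eigenform $u\omega$. The filtration of Yu and Zuo (\cite{YuZu13}) bounds the poles of $u$ in terms of its Lyapunov exponent and prevents the exponents from clustering (Section \ref{poles}).
\item[ii)] The eigenforms with small exponents are used to solve $\db$-equations. The solutions impose two linear relations on the derivatives of the eigenforms with large exponents (Section \ref{relations}).
\item[iii)] It follows that the functions $u$ with large exponents depend on only one of the two variables of the universal curve. The flat coordinate then satisfies a linear wave equation (Section \ref{mainsec}).
\item[iv)] A count of zeros and poles shows that the quadratic differential satisfies a linear wave equation, too. Together the two equations can be integrated, and the solution is the Chebyshev family (Section \ref{integration}).
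\end{itemize}

We obtain M\"oller's conjecture in the same range:

\medskip
{\bf Corollary \ref{cyclo}:} If $r\geq 50(h+n)$, then $K=\QQ(\cos 2\pi/\ell)$ for some $\ell$.
\medskip

We also obtain a finiteness statement in which the genus of $X$ is not fixed (Cor.\ \ref{finite}). The general conjecture and the general classification remain open. We prove nothing for $r<50(h+n)$, nor for surfaces without an involution.

\section{Notation}\label{Not}

{\bf Quadratic differentials}
\newline
Let $Y$ be a compact Riemann surface of genus $h$. Let $q$ be a quadratic differential on $Y$ that is not a square, with $k$ simple poles and with zeros $Z_1,\ldots,Z_n$ of orders $d_j-2\geq 1$. On the canonical double cover $X\to Y$ it becomes the square of a holomorphic form $\omega$. We write $\iota$ for the covering involution, $\Sigma$ for the set of zeros of $\omega$, and $Z=\sum Z_j$. Functions on $X$ are called even or odd according to the action of $\iota$. Throughout, $(X,\omega)$ is a Veech surface with $r>1$, so that $n\geq 1$. We put
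$$ N=h+n,\qquad D=\tfrac12\sum_j d_j,\qquad \epsilon=N/D,\qquad \Delta_a=\sum_j\lfloor ad_j/2\rfloor Z_j\quad (a\geq 0).$$
Then
\begin{equation}\label{degs}
k=2D-2n-4h+4,\qquad aD-n<\deg\Delta_a\leq aD,\qquad \deg\Delta_{2\epsilon}>2h.
\end{equation}

{\bf The Teichm\"uller disc}
\newline
Write $\omega=dx+i\,dy$. For $t\in\HH$ the charts $z=x+ty$ define a complex structure $X_t$ on the same underlying surface. From now on $\omega$ denotes $dx+t\,dy$ and $q=\omega^2$. The curves $Y_t=X_t/\iota$ form a complex surface $\cY\to\HH$. At a singularity of $q$ with cone angle $d\pi$ we center $z$, and $(t,z^{2/d})$ are coordinates on $\cY$. The space
$$R_a=H^0(Y_t,\Delta_a)$$
consists of the even holomorphic functions on $X_t\smallsetminus\Sigma$ that are $O(|z|^{-a})$ at $\Sigma$. The anti-invariant holomorphic forms on $X_t$ are the $v\omega$ with $v\in R_a$ for some $a<1$.

\medskip
{\bf Eigenforms}
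\newline
Choose a torsion free subgroup $\Gamma$ of finite index in the affine group that commutes with $\iota$ and fixes $\Sigma$ pointwise. We may suppose that the family over $C=\HH/\Gamma$ has a stable model over $\ol C$. By \cite{Mo06a} the real variation of Hodge structures on $H^1(X_t)$ has mutually orthogonal direct summands $\LL_\sigma$ of rank two, one for each embedding $\sigma:K\to\RR$. They are the Galois conjugates of $\LL_\id=\langle dx,dy\rangle$, hence anti-invariant. Their $(1,0)$-parts extend to line bundles $\cL_\sigma$ on $\ol C$, and $\bigoplus\cL_\sigma$ is a direct summand of the anti-invariant Hodge bundle $\cE$. We write $\cL=\cL_\id$. The monodromy of $\LL_\sigma$ contains non-trivial unipotent elements. Hence its period map is not constant and $\deg\cL_\sigma>0$.

By \cite{KeSm00} the trace of any hyperbolic element of $\Gamma$ generates $K$. Moreover $K$ depends only on the $\QQ$-span of the absolute periods of $\omega$, so it does not change under translation covers.

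\medskip
{\bf Degrees}
\newline
The zeros of $\omega$ extend to sections of the stable model that avoid the nodes. The cotangent line along a zero of order $\mu$ has degree $\deg\cL/(\mu+1)$ (\cite{ChMo12}, \cite{YuZu13}). The quotient $\deg\cE/\deg\cL$ is the sum of the non-negative anti-invariant Lyapunov exponents (\cite{BoMo10}, \cite{EKZ14}). By \cite{EKZ14} Thm.~2 it exceeds the sum of the non-negative invariant ones by the right hand side of
\begin{equation}\label{ekz}
\frac{\deg\cE}{\deg\cL}\;\geq\;\frac14\Big(k+\sum_{d_j\ \rm odd}\frac1{d_j}\Big).
\end{equation}

{\bf Torsion}
\newline
By \cite{Mo06b} the difference of two zeros of $\omega$ is torsion in the quotient of the Jacobian that corresponds to $\bigoplus\LL_\sigma$. Thus the integral of a section of $\cL_\sigma$ along a path between two zeros is a rational combination of its absolute periods, with coefficients independent of $t$.

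\medskip
{\bf Regular polygons}
\newline
The curve $\eta^2=v^\ell-1$ with the form $dv/\eta$ is glued from two regular $\ell$-gons (\cite{Ve89}). For odd $\ell$ this is $\Pi_\ell$. For even $\ell$ its quotient by $(v,\eta)\mapsto(-v,-\eta)$ is $\Pi_\ell$. The trace field is $\QQ(\cos 2\pi/\ell)$. We denote by $T_\ell$ the Chebyshev polynomial with $T_\ell(\cosh\theta)=\cosh\ell\theta$.

\section{Pole orders of eigenforms}\label{poles}

We define the {\em weight} of a coherent sheaf $\cF$ on $\ol C$ by
$$w(\cF)=\rk\cF-\deg\cF/\deg\cL$$
and put $w_\sigma=w(\cL_\sigma)$. So $1-w_\sigma$ is the Lyapunov exponent of $\LL_\sigma$. For $0\leq a<1$ let $\cE(a)\subset\cE$ be the subbundle with general fibre $R_a\omega$. This filtration is due to Yu and Zuo (\cite{YuZu13}, see \cite{ChYu23} for quadratic differentials). The principle behind part i) below appears in \cite{BHM16}, and it is also the starting point of Lee's work.

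\begin{Prop}\label{weights}
\begin{itemize}
\item[i)] For $\sigma\neq\id$ we have $0<w_\sigma<1$ and $\cL_\sigma\subset\cE(w_\sigma)$.
\item[ii)] If $w_\sigma\geq a+2\epsilon$ for all $\sigma$ in a set $S$, then the projection $\cE(a)\to\bigoplus_{\sigma\in S}\cL_\sigma$ has rank at most $h$.
\item[iii)] An interval $[a,b]$ contains $w_\sigma$ for at most $(b-a)D+3N$ embeddings $\sigma\neq\id$.
\item[iv)] We have $r\leq D+\frac12$.
\end{itemize}
\end{Prop}

{\bf Proof:} List the pairs of integers $(j,e)$ with $0<2e<d_j$ so that the numbers $2e/d_j$ form a non-decreasing sequence $\rho_1\leq\ldots\leq\rho_M$. The Riemann--Hurwitz formula gives $\rk\cE=M+1-h$. Since $r\leq\rk\cE$ and $M\leq D-n/2$, we obtain iv).

Allowing one more pole at $Z_j$ for each pair in the list, we obtain subbundles
$$\cL=\cE_0\subset\cE_1\subset\ldots\subset\cE_M=\cE.$$
Each $\cE(a)$ occurs among them. Exactly $h$ of the quotients $\cE_i/\cE_{i-1}$ vanish. By Riemann--Roch these have $i<2h$, hence $\rho_i\leq 2\epsilon$. The other quotients are line bundles. A section of $\cE_i$ has the form $O(|z|^{-\rho_i})\,dz$ at a zero of order $\mu$ above the relevant $Z_j$. Its leading coefficient embeds $\cE_i/\cE_{i-1}$ into the power $(1-\rho_i)(\mu+1)$ of the cotangent line. Hence this quotient has weight $\rho_i+\delta_i$ with $\delta_i\geq 0$.

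Summing over $e$ for each $j$ we find
$$\sum_{i=1}^M(1-\rho_i)=\frac14\Big(\sum_j(d_j-2)+\sum_{d_j\ \rm odd}\frac1{d_j}\Big)=h-1+\frac14\Big(k+\sum_{d_j\ \rm odd}\frac1{d_j}\Big).$$
So (\ref{ekz}) says that $w(\cE)\leq\sum_{i=1}^M\rho_i$, and therefore
\begin{equation}\label{excess}
\sum\delta_i\leq 2h\epsilon.
\end{equation}

For i) take the least $i$ with $\cL_\sigma\subset\cE_i$. Then $i\geq 1$, and the non-zero map $\cL_\sigma\to\cE_i/\cE_{i-1}$ gives $w_\sigma\geq\rho_i$. We have $w_\sigma<1$ because $\deg\cL_\sigma>0$.

For ii) let $\cF$ be the image and $l$ its rank. Since $\det\cF$ maps non-trivially to a tensor product of $l$ of the $\cL_\sigma$ with $\sigma\in S$, we have $w(\cF)\geq l(a+2\epsilon)$. On the other hand the $\cE_i$ induce a filtration of $\cF$. Each of its quotients is a torsion sheaf, or is isomorphic to $\cL$, or to some $\cE_i/\cE_{i-1}$ with $\rho_i\leq a$. By (\ref{excess}) we get $w(\cF)\leq la+2h\epsilon$. Hence $l\leq h$.

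For iii) we may suppose $0\leq b<1$. The sum of the $\cL_\sigma$ in question lies in $\cE(b)$. If $a<2\epsilon$, its rank is at most $\deg\Delta_b\leq(b-a)D+2N$. Otherwise it meets $\cE(a-2\epsilon)$ in rank at most $h$ by ii). The corank of $\cE(a-2\epsilon)$ in $\cE(b)$ is at most $(b-a)D+2N+n$ by (\ref{degs}).
\hfill$\Box$

\section{Differential relations}\label{relations}

From now on $t$ varies in a small disc $B\subset\HH$. We replace $B$ by a smaller disc whenever we need to avoid special parameters.

\medskip
{\bf Calculus in the flat charts}
\newline
For a function $f$ on $B\times(X\smallsetminus\Sigma)$ we put
$$\dot f=\partial_tf\quad(x,y\ \text{fixed}),\qquad f'=\partial_xf,\qquad \db f=(\partial_y-t\partial_x)f.$$
Then $f$ is holomorphic on $X_t$ if and only if $\db f=0$. On $X$ we have
\begin{equation}\label{comm}
df=f'\omega+(\db f)\,dy,\qquad \db\dot f=(\db f)^{\displaystyle\cdot}+f'.
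\end{equation}
The dot preserves parity and the other two operations reverse it.

We call $f$ {\em tame} if near each point of $X$ it is a polynomial in $y$ whose coefficients are holomorphic on the total space, except for poles along $\Sigma$. We say that $f$ has order $\geq e$ if $f=O(|z|^e)$ at $\Sigma$, and order $>e$ if $f=o(|z|^e)$. The dot acts on the coefficients as $\partial_t+y\partial_z$, so it preserves these conditions. The other two operations lower the order by at most one. We write $\int f$ for $\int_Xf\,dx\wedge dy$. By Stokes' theorem
\begin{equation}\label{stokes}
\int f'=\int\db f=0\qquad\text{if $f$ has order $>-1$}.
\end{equation}

Closed one-forms whose coefficients have order $>-1$ define classes in $H^1(X,\CC)$, and their cup product is computed by integration. For $v\in R_a$ the $l$-th derivative of $v\omega$ with respect to $t$ is $(\partial_t^lv)\,\omega+l(\partial_t^{l-1}v)\,dy$. Hence for families of anti-invariant holomorphic forms $U\omega$ and $v\omega$ we have
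\begin{equation}\label{cup}
\langle[U\omega],\partial_t^l[v\omega]\rangle=l\int U\,\partial_t^{l-1}v\qquad(l\geq 1).
\end{equation}
For $l=1$ this is the classical variational formula of Ahlfors and Rauch.

\begin{Lemma}\label{solve}
Let $f$ be tame, even or odd, and of order $>e-1$. Suppose that for all $t$ we have $\int f\varphi=0$ for every holomorphic function $\varphi$ on $X_t\smallsetminus\Sigma$ that has order $\geq-1-e$ and the same parity as $f$. Then $f=\db g$ for a tame $g$ of order $>e$ and of the opposite parity.
\end{Lemma}

{\bf Proof:} Since $\db y=1$, we get local tame solutions of order $>e$ by integrating the polynomial in $y$. Their differences form a holomorphic \v{C}ech cocycle on the total space. It takes values in the line bundle of functions that are holomorphic off $\Sigma$ and of order $>e$. On each fibre the Serre dual of its first cohomology consists of the forms $\varphi\omega$ with $\varphi$ of order $\geq-1-e$. By (\ref{stokes}) the pairing with our class is a constant multiple of $\int f\varphi$, which vanishes for both parities of $\varphi$. So the class vanishes on each fibre. By base change it vanishes over a smaller disc. We glue the corrected local solutions and project to the required parity.
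\hfill$\Box$

\medskip
{\bf Picard--Fuchs equations}

\begin{Lemma}\label{PF}
Let $\sigma\neq\id$. There is a generator $u\omega$ of $\cL_\sigma$ over $B$ with $\int u^2=1$, a holomorphic function $c(t)$ and an odd tame function $\Psi$ such that
$$\Psi'=\ddot u+cu,\qquad\db\Psi=2\dot u.$$
At each point of $\Sigma$ the order of $\Psi$ exceeds that of $u$ by at least one. The function $H=\dot u^2-u'\Psi$ is meromorphic on $Y_t$ and $\int H=c$. Finally, $c\,dt^2$ extends to a non-zero $\Gamma$-invariant meromorphic quadratic differential on $\HH$.
\end{Lemma}

{\bf Proof:} By (\ref{cup}) the integral $\int u^2$ is the Wronskian of the two periods of $u\omega$. It is not identically zero and we normalize it to be $1$. Then $\partial_t^2[u\omega]=-c\,[u\omega]$, where $2c$ is the Schwarzian derivative of the period map of $\LL_\sigma$. This map is equivariant, so $c\,dt^2$ is $\Gamma$-invariant. If $c=0$, the period map is a M\"obius transformation. Then $\sigma$ fixes the traces of all squares in $\Gamma$, which forces $\sigma=\id$.

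The anti-invariant form $(\ddot u+cu)\,\omega+2\dot u\,dy$ is exact, and we let $\Psi$ be its odd primitive. For $P\in\Sigma$ the torsion condition shows that $\int_{\iota P}^Pu\omega$ is annihilated by $\partial_t^2+c$. Hence $\Psi(P)=\Psi(\iota P)=-\Psi(P)$. So near $P$ we have $\Psi=\ddot F+cF$, where $F$ is the primitive of $u\omega$ that vanishes at $P$. This gives the bound on the order. The same formula, with a suitable local primitive, shows that $\Psi$ is tame at the other points.

The function $H$ is even, and $\db H=2\dot uu'-2u'\dot u=0$ by (\ref{comm}). Since $u\Psi$ has order $\geq 1-2w_\sigma>-1$, we get
$$\int H=\int(\dot u^2+u\ddot u)+c=\tfrac12\,\partial_t^2\int u^2+c=c.\eqno\Box$$

{\bf Chains}
\newline
For the rest of the paper we suppose $r\geq 50N$. Then $D\geq 49N$ by Prop.\ \ref{weights} iv). Choose $32$ embeddings $\sigma\neq\id$ with the smallest weights, and let $u_i,c_i,\Psi_i$ ($1\leq i\leq 32$) be their data from Lemma \ref{PF}. Let $w$ be the largest of these weights and put
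$$a=w+2\epsilon,\qquad S=\{\sigma:\ w_\sigma>w+4\epsilon\}.$$
By Prop.\ \ref{weights} iii) we have $|S|\geq(r-1)-31-7N\geq 7N$. In particular $a<1$.

A {\em chain} is a triple $(U,\Phi,\Theta)$ of tame functions of orders $>a-2$, $>a-1$ and $>a$ respectively, such that $U$ and $\Theta$ are even, $\Phi$ is odd, and
$$\db U=0,\qquad\db\Phi=U,\qquad\db\Theta=\Phi.$$

If $\varphi$ is odd and holomorphic on $X_t\smallsetminus\Sigma$, then $\varphi\omega$ descends to a holomorphic one-form on $Y_t\smallsetminus Z$. For $b\geq 0$ the function $\varphi$ has order $>b-1$ if and only if this form lies in $H^0(K_Y-\Delta_b)$. It has order $\geq-b-1$ if and only if the form lies in $H^0(K_Y+\Delta_b+Z)$.

\begin{Lemma}\label{apolar}
Every chain satisfies $\ \Theta u_i'-\Phi\dot u_i+\frac12U\Psi_i=0\ $ for $1\leq i\leq 32$.
\end{Lemma}

{\bf Proof:} The left hand side is odd. Applying $\db$ to it gives $\Phi u_i'-U\dot u_i-\Phi u_i'+U\dot u_i=0$. Each of the three terms has order $>a-1-w=2\epsilon-1$. So it defines a section of $K_Y-\Delta_{2\epsilon}$, which has negative degree by (\ref{degs}).
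\hfill$\Box$

\begin{Lemma}\label{exist}
There are two chains $(U,\Phi,\Theta)$ whose first entries are linearly independent on $X_t$, and for each of which
$$U^*=\dot U-\Phi',\qquad\Phi^*=\dot\Phi-2\Theta'$$
are the first two entries of another chain.
\end{Lemma}

{\bf Proof:} We look for $U\omega$ among the sections of $\bigoplus_{\sigma\in S}\cL_\sigma$ over $B$ and count the conditions. They will all be linear over the holomorphic functions on $B$.

By Prop.\ \ref{weights} ii) the projection of $\cE(a)$ to this bundle is spanned by at most $h$ sections. We require that $[U\omega]$ be orthogonal to their first three derivatives. These are at most $3h$ conditions. The projection is flat and orthogonal, and holomorphic forms are orthogonal to each other. So (\ref{cup}) gives
$$\int Uv=\int U\dot v=\int U\ddot v=0$$
for every holomorphic family $v\in R_a$. By Lemma \ref{solve} the function $\Phi$ exists. It is unique because $H^0(K_Y-\Delta_a)=0$.

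For the existence of $\Theta$ we need $\int\Phi\varphi=0$ whenever $\varphi\omega\in H^0(K_Y+\Delta_a+Z)$. By Riemann--Roch the exact forms $dv=v'\omega$ with $v\in R_a$ have codimension $2h+n-1$ in this space. For these (\ref{comm}) and (\ref{stokes}) give
$$\int\Phi v'=\int\Phi\,\db\dot v=-\int U\dot v=0.$$
So $2h+n-1$ further conditions suffice. The function $\Theta$ is unique, since it vanishes on $\Sigma$.

The functions $U^*$ and $\Phi^*$ have the right orders and parities, and (\ref{comm}) shows $\db U^*=0$ and $\db\Phi^*=U^*$. Differentiating $\int\Phi v'=0$ we get $\int\dot\Phi v'=-\int\Phi\dot v'$. Moreover
$$\int\Theta'v'=-\int\Theta v''=-\int\Theta\,\db\dot v'=\int\Phi\dot v'.$$
As $\db\ddot v=2\dot v'$, it follows that
$$\int\Phi^*v'=-3\int\Phi\dot v'=\frac32\int U\ddot v=0.$$
So again $2h+n-1$ conditions suffice to complete $(U^*,\Phi^*)$ to a chain. They are linear: multiplying $U$ by $f(t)$ replaces $\Phi^*$ by $f\Phi^*+\dot f\Phi$, and $\Phi$ already satisfies them.

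The total number of conditions is at most $7h+2n-2\leq|S|-2$.
\hfill$\Box$

\begin{Prop}\label{prop}
On a dense open subset of $B\times X$ the vectors $(u_i',\dot u_i,\Psi_i)$, $1\leq i\leq 32$, are proportional to each other.
\end{Prop}

{\bf Proof:} All functions involved are real analytic. By Lemma \ref{apolar} it suffices to find two chains that are not proportional at some point. Suppose there are none. Then the two chains of Lemma \ref{exist} have the form $U_1\cdot(1,\alpha,\beta)$ and $U_2\cdot(1,\alpha,\beta)$, and both satisfy
$$0=U\Phi^*-U^*\Phi=U^2(\dot\alpha+\alpha\alpha'-2\beta')+UU'(\alpha^2-2\beta).$$
Since $U_1'/U_1\neq U_2'/U_2$, this gives $2\beta=\alpha^2$ and $\dot\alpha=\alpha\alpha'$.

We have $\db\alpha=1$, so locally $\alpha=y+A$ with $A$ meromorphic. In the coordinates $(t,z)$ the last equation reads $A_t=AA_z$. Suppose that for general $t$ the function $A$ has a pole, say with leading exponent $e<0$ in $z-z_0(t)$. At $\Sigma$ this exponent may be fractional. Then $AA_z$ has leading exponent $2e-1$, while that of $A_t$ is at least $e-1$. Hence $A$ has no poles and $\alpha$ is bounded. Now (\ref{stokes}) gives $\int 1=\int\db\alpha=0$, a contradiction.
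\hfill$\Box$

\section{Teichm\"uller curves with trace field of large degree}\label{mainsec}

We can now turn to the main result.

\begin{Thm}\label{main}
Let $(X,\omega)$ be the canonical double cover of a quadratic differential of genus $h$ with $n$ zeros and any number of simple poles. If $(X,\omega)$ is a Veech surface with $r\geq 50(h+n)$, then it is a translation cover of a surface in the $\GL_2^+(\RR)$-orbit of some $\Pi_\ell$.
\end{Thm}

{\bf Separation of variables}
\newline
Put $\xi=u_1$, $c=c_1$ and $H=\dot\xi^2-\xi'\Psi_1$. By Lemma \ref{PF} neither $c$ nor $H$ vanishes identically. Near a general point $(t,\xi)$ are coordinates on $\cY$. In what follows subscripts denote partial derivatives in holomorphic coordinates.

By Prop.\ \ref{prop} we have $du_i\wedge d\xi=0$ on $\cY$. So locally $u_i=f_i(\xi)$ with $f_i$ independent of $t$, and $\Psi_i=f_{i,\xi}\Psi_1$. We apply $\partial_x$ to this equation and insert $\Psi_i'=\ddot u_i+c_iu_i$. The result is
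\begin{equation}\label{ode}
Hf_{i,\xi\xi}-c\,\xi f_{i,\xi}+c_if_i=0.
\end{equation}

\begin{Lemma}
The quotient $H_0=H/c$ is locally a function of $\xi$ alone.
\end{Lemma}

{\bf Proof:} Suppose not. Divide (\ref{ode}) by $c$, differentiate with respect to $t$ at fixed $\xi$, and fix a general $t$. We obtain $f_{i,\xi\xi}=\mu_i\,g(\xi)f_i$ for $i=2,3$. The constants $\mu_i$ are non-zero because $1,u_1,u_i$ are linearly independent. Then (\ref{ode}) gives $\xi f_{i,\xi}/f_i=\mu_i\beta(\xi)+\gamma_i$, with $\beta=gH/c$ and constants $\gamma_i$. Differentiating once more we find
$$\mu_i\beta^2+(2\gamma_i-1)\beta+(\gamma_i^2-\gamma_i)/\mu_i=\xi^2g-\xi\beta_\xi\qquad(i=2,3).$$
If $\beta$ were not constant, then $\mu_2=\mu_3$ and $\gamma_2=\gamma_3$, so $u_2$ and $u_3$ would be proportional. Hence $\beta$ is constant and $f_2$ is a multiple of $\xi^e$ with $e\neq 0,1$. Now (\ref{ode}) shows that $H/\xi^2$ depends only on $t$. Since $\int H=c$ and $\int\xi^2=1$, we get $H=c\,\xi^2$, contrary to the assumption.
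\hfill$\Box$

\medskip
{\bf The wave equation}
\newline
We define $\tau(t)$ and local functions $\theta(\xi)$ and $s(\theta)$ by
\begin{equation}\label{defs}
d\tau^2=c\,dt^2,\qquad d\theta^2=\frac{d\xi^2}{H_0},\qquad 2\,\frac{ds}s=-\frac{dH_0}{2H_0}-\frac{\xi\,d\xi}{H_0}.
\end{equation}
The differentials $d\theta^2$ and $ds/s$ are single-valued and meromorphic on $\cY$ over $B$. On each $Y_t$ we have the meromorphic differential operator
$$\cD=H_0\partial_\xi^2-\xi\partial_\xi=\partial_\theta^2+2\,\frac{s_\theta}s\,\partial_\theta.$$
By (\ref{ode}) it preserves the $33$-dimensional space $W=\langle 1,u_1,\ldots,u_{32}\rangle\subset R_w$.

\begin{Lemma}\label{wave}
As a function of $(t,\theta)$ the flat coordinate satisfies
\begin{equation}\label{zwave}
z_{tt}=c\,s^2\,(z_\theta/s^2)_\theta.
\end{equation}
\end{Lemma}

{\bf Proof:} Choose a local function $F(t,z)$ with $F_z=\xi$ and $\Psi_1=\ddot F+cF$. In the coordinates $(t,z)$ we have $H=F_{tz}^2-F_{zz}(F_{tt}+cF)$. Hence the Legendre transform $G(t,\xi)=\xi z-F$ satisfies $G_\xi=z$ and $G_{tt}=Hz_\xi+cF$. Differentiating with respect to $\xi$ gives
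$$z_{tt}=c\,\big((H_0z_\xi)_\xi+\xi z_\xi\big),$$
and this is (\ref{zwave}).
\hfill$\Box$

\medskip
The next proposition determines $q$. We postpone its proof to Section \ref{integration}.

\begin{Prop}\label{formula}
There are constants $\kappa\neq 0$ and $\nu$ and a function $\gamma(t)$ such that, after translating $\theta$ and $\tau$,
\begin{equation}\label{qformula}
s_{\theta\theta}=\nu^2s,\qquad q=\gamma(t)\,\frac{s^2\,d\theta^2}{\cosh\kappa\theta-\cosh\kappa\tau}.
\end{equation}
Moreover $\cosh\kappa\theta$ and $s^2$ are single-valued meromorphic functions on $\cY$ over $B$.
\end{Prop}

{\bf Proof of Thm.\ \ref{main}:} If $s$ were constant, $q$ would be the pullback under $v=\cosh\kappa\theta$ of a quadratic differential on $\PP^1$ with four simple poles. Then $X_t$ would cover a torus and $r=1$. So $s$ is not constant. Since $s^2$ is algebraic over $\CC(\cosh\kappa\theta)$, the quotient $\nu/\kappa$ is a non-zero rational number.

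We claim that $s$, as an entire function of $\theta$, has zeros. Otherwise $s$ is a multiple of $e^{\pm\nu\theta}$. Choose $l$ such that $e^{\nu\theta}$ is a power of $\lambda=e^{\kappa\theta/l}$. Consider the double cover $\eta^2=\cosh\kappa\theta-\cosh\kappa\tau$ of the $\lambda$-line and the form $\omega^0=\sqrt\gamma\,s\,d\theta/\eta$. This family of curves and the family $X_t$ have a common finite cover on which $\omega^0$ and $\omega$ agree. Therefore $\omega^0$ is holomorphic, which forces $|2\nu|<|\kappa|$. Moreover $\langle[\omega^0],\partial_t[\omega^0]\rangle$ is a non-zero multiple of $\langle[\omega],\partial_t[\omega]\rangle=\int 1$. The automorphism $\theta\mapsto\theta+2\pi i/\kappa$, $\eta\mapsto\eta$ preserves the cup product and multiplies $\omega^0$ by $e^{\pm 2\pi i\nu/\kappa}$. So $2\nu/\kappa\in\ZZ$, a contradiction.

Next we claim that every zero $\theta_1$ of $s$ is a zero of $\sinh\kappa\theta$. Suppose not, and take $t$ general. Since $\cosh\kappa\theta$ is a finite map $Y_t\to\PP^1$, we can continue $\theta$ analytically to a point where it takes the value $\theta_1$. Near this point $\theta$ is holomorphic on $\cY$, and $q$ vanishes along $\theta=\theta_1$ by (\ref{qformula}). So this curve is one of the sections $Z_j$. Along it $z$ is an affine function of $t$. But $s$ and $z_\theta$ both have a simple zero at $\theta_1$, so (\ref{zwave}) gives $z_{tt}=-c\,z_{\theta\theta}\neq 0$ there. This proves the claim.

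After translating $\theta$ by a zero of $s$ we conclude that $s$ is a multiple of $\sinh\nu\theta$ and that $\ell=|\kappa/\nu|$ is an integer. With $v=\cosh\nu\theta$ and $b=\pm\cosh\kappa\tau$, the differential $q$ is a multiple of
$$\frac{dv^2}{T_\ell(v)-b}.$$
Both $v^2$ and $T_\ell(v)$ are meromorphic on $Y_t$. For odd $\ell$ it follows that $v$ is meromorphic, and $(X_t,\omega)$ is a translation cover of the curve
\begin{equation}\label{cheb}
\eta^2=T_\ell(v)-b
\end{equation}
with a multiple of $dv/\eta$. For even $\ell$ it is in the same way a translation cover of the quotient of (\ref{cheb}) by $(v,\eta)\mapsto(-v,-\eta)$.

These are the known equations for the Teichm\"uller curve of $\Pi_\ell$ (\cite{Lo05}), but we can also conclude directly. Call the covered surface $X^0_t$. It has genus at least two because $r>1$. Its relative periods are rational combinations of those of $X_t$, so the $X_t^0$ lie in one $\GL_2^+(\RR)$-orbit. By the theorem of de Franchis a subgroup of finite index in $\Gamma$ descends to $X_t^0$. So this orbit is closed and, up to scale, an algebraic curve. Since $b$ is not constant, the orbit contains the whole family and its limit for $b\to\infty$. After rescaling $v$ this limit is $\Pi_\ell$.
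\hfill$\Box$

\begin{Cor}\label{cyclo}
If $r\geq 50(h+n)$, then $K=\QQ(\cos 2\pi/\ell)$ for some $\ell$.
\end{Cor}

{\bf Proof:} The surfaces $(X,\omega)$ and $\Pi_\ell$ have the same trace field.
\hfill$\Box$

\medskip
The next corollary does not assume $r\geq 50N$. It applies in particular when $r\geq 3$ is the dimension of the Prym variety, which is the analogue of algebraic primitivity for quadratic differentials.

\begin{Cor}\label{finite}
Fix $h$, $n$ and $\delta>0$. Consider the Teichm\"uller curves generated by quadratic differentials of genus $h$ with $n$ zeros and an arbitrary number $k$ of simple poles, such that $r\geq\max(3,\delta k)$. All but finitely many of them come from covers of regular polygon surfaces.
\end{Cor}

{\bf Proof:} For the exceptions Thm.\ \ref{main} gives $k<50(h+n)/\delta$, so the genus of $X$ is bounded. By \cite{EFW18} there are only finitely many orbits of Veech surfaces with $r\geq 3$ in each genus. Each surface has only finitely many involutions.
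\hfill$\Box$

\section{Proof of Prop.\ \ref{formula}}\label{integration}

Put $\psi=c^{1/4}z_\theta/s$, so that $q=c^{-1/2}s^2\psi^2\,d\theta^2$. We use $(\tau,\theta)$ as local coordinates. Differentiating (\ref{zwave}) with respect to $\theta$ gives
\begin{equation}\label{psiwave}
\psi_{\theta\theta}-\psi_{\tau\tau}=\Lambda\psi,\qquad\Lambda=V(\theta)-V_0(\tau),\qquad V=\frac{s_{\theta\theta}}s,\qquad V_0=\frac{(c^{1/4})_{\tau\tau}}{c^{1/4}}.
\end{equation}

The function $V_0$ is not constant. Indeed, $c^{1/4}$ and $t\,c^{1/4}$ both solve $f_{\tau\tau}=V_0f$. If $V_0$ were constant, $t$ would be a M\"obius transform of $\tau$ or of an exponential in $\tau$. Then $c\,dt^2$ would be rational. Its poles would form a finite non-empty $\Gamma$-invariant subset of $\PP^1$, which is impossible for a lattice.

\begin{Lemma}\label{square}
We have $(\psi^2)_{\theta\theta}=(\psi^2)_{\tau\tau}$. Moreover some branch of $\psi^2$ has a pole at a finite value of $\theta$.
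\end{Lemma}

{\bf Proof:} The function
\begin{equation}\label{Qdef}
Q=\frac{(\psi^2)_{\theta\theta}-(\psi^2)_{\tau\tau}}{2\psi^2}=\Lambda+\Big(\frac{\psi_\theta}\psi\Big)^2-\Big(\frac{\psi_\tau}\psi\Big)^2
\end{equation}
is single-valued and meromorphic on $Y_t$. We show that it has more zeros than poles unless it vanishes.

We may suppose that the zeros and poles of $q$ and $d\theta^2$ on the fibres, together with the poles of $ds/s$, form disjoint sections over $B$ with constant orders. For $p\in Y_t$ let $m=m(p)$ be the order of $d\theta^2$. Choose coordinates $(t,\zeta)$ centered along the section through $p$, if there is one, such that $z=z_0(t)+\zeta^{d/2}$. Here $d=2$ at a regular point of $q$, and $z_0=0$ at a singular point.

\smallskip
{\em Local estimates.} In these coordinates $\theta_\zeta$ is $\zeta^{m/2}$ times a unit. Since $d\theta$ is closed, $\theta_t=O(1)+O(\zeta^{m/2+1})$. So differentiation with respect to $t$ at fixed $\theta$, which is $\partial_t-(\theta_t/\theta_\zeta)\partial_\zeta$, lowers the order in $\zeta$ by at most $\frac12\max(m+2,0)$. On $Y_t$ we can write (\ref{zwave}) as
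\begin{equation}\label{dlog}
d\log\frac{z_\theta}{s^2}=\frac{z_{tt}}c\,\frac{d\theta^2}{dz}.
\end{equation}
The right hand side is $O(\zeta^m)\,d\zeta+O(\zeta^{m+1-\max(m+2,0)})\,d\zeta$. Hence $ds/s$ has a pole of order at most $\max(1,-m)$. It follows that $s_\theta/s$, $\psi_\theta/\psi$ and $\psi_\tau/\psi$ have order at least $-1-|m|/2$. So $Q$ has a pole of order at most $|m|+2$ at $p$.

Suppose now that $m=0$ and $p\notin Z$. Then $(\tau,\theta)$ are coordinates at $p$ and there are three cases.
\begin{itemize}
\item[a)] $q$ is regular at $p$. Then $s$ is a unit by (\ref{dlog}), and $Q$ is regular.
\item[b)] $q$ has a pole and $ds/s$ is regular. Write $\psi=\sum_{i\geq 0}\psi_i(\tau)(\theta-\theta_0(\tau))^{i-1/2}$ with $\psi_0\neq 0$. The two most singular terms of (\ref{psiwave}) show that $d\theta_0/d\tau=\pm 1$ and that $\psi_0$ is constant. So the polar part $\psi_0^2/(\theta-\theta_0(\tau))$ of $\psi^2$ is annihilated by $\partial_\theta^2-\partial_\tau^2$. Hence $Q(p)=0$.
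\item[c)] $q$ and $ds/s$ both have a pole. Since $s$ depends only on $\theta$, the section through $p$ is a level set, say $\theta=0$. Then $z$ is $\theta^{1/2}$ times a unit. By (\ref{dlog}) the function $s^2$ is $\theta^{-1/2}$ times a unit. So $\cD$ has exponents $0$ and $3/2$.
\end{itemize}
Let $k_b$ and $k_c$ be the numbers of points of type b) and c), and let $m_+=\sum_p\max(m(p),0)$.

\smallskip
{\em The Pl\"ucker formula.} Let $o_0<\ldots<o_{32}$ be the vanishing orders at $p$ of the linear system $W\subset H^0(\Delta_w)$. Then
$$\sum_p\sum_i(o_i-i)=33\,\big(\deg\Delta_w+32(h-1)\big)\leq 33\,(D+32h).$$
If $m\geq 1$, then $ds/s$ has at most a simple pole. So $\cD$ lowers the order of a function by exactly $m+2$, unless this order is a root of the quadratic indicial polynomial. As $\cD$ preserves $W$, the $o_i$ lie in at most two classes modulo $m+2$. Therefore $o_{i+2}\geq o_i+m+2$, and $p$ contributes at least $m\sum_i\lfloor i/2\rfloor=256\,m$. At a point of type c) the same argument shows that all $o_i$ are even, and $p$ contributes more than $256$. We obtain
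$$m_++k_c\leq\frac{33}{256}\,(D+32h).$$

{\em The count.} Since $\sum m(p)=4h-4$, we have $\sum|m(p)|\leq 2m_++4$. By the local estimates $Q$ has at most $E=3\sum|m(p)|+2k_c+2n$ poles, counted with multiplicity. On the other hand $k_b\geq k-\sum|m(p)|-k_c$. Using (\ref{degs}) we find
$$k_b-E\;\geq\;k-8(m_++k_c)-2n-16\;\geq\;\frac{31}{32}\,D-37h-4n-12.$$
This is positive because $D\geq 49N$. So $Q=0$. Also $k_b>0$, which gives the second assertion.
\hfill$\Box$

\medskip
By Lemma \ref{square} we can write $\psi^2=A_1(\theta+\tau)-A_2(\theta-\tau)$ locally. For the rest of this section a prime denotes the derivative of a function of one variable. Equation (\ref{psiwave}) becomes
\begin{equation}\label{AB}
\Lambda=\frac{A_1'A_2'}{(A_1-A_2)^2}.
\end{equation}
This is Liouville's classical solution of the equation
\begin{equation}\label{liouville}
(\partial_\theta^2-\partial_\tau^2)\log\Lambda=-8\Lambda.
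\end{equation}
The function $\Lambda$ is not zero. It determines $(A_1,A_2)$ up to a common M\"obius transformation, because its integral over a rectangle in the variables $\theta\pm\tau$ is the logarithm of a cross-ratio of values of $A_1$ and $A_2$.

\medskip
{\bf Proof of Prop.\ \ref{formula}:} Choose a zero $Z_j$ at which $\xi$ has a pole. By Lemma \ref{PF} we have $H=O(\xi^2)$ there, so $m\leq-2$.

Suppose $m<-2$. By (\ref{defs}) the form $ds/s$ has order exactly $m+1$, so $s_\theta/s$ is unbounded. On the other hand $(s_\theta/s)_\theta$, $z_{\theta\theta}/z_\theta$ and $\psi_\tau/\psi$ are bounded. Then (\ref{Qdef}) shows $Q\sim 2(s_\theta/s)^2$, contradicting $Q=0$.

So $m=-2$. The residue of the closed form $d\theta$ does not depend on $t$. Our equations keep their form if we multiply $\theta$ and $\tau$ by a common constant and $c$ by its square. We may therefore suppose that $\zeta=e^\theta$ is a local coordinate at $Z_j$. By (\ref{defs}) the form $ds/s$ has at most a simple pole. Hence for some constants $\nu$ and $\kappa$ we have
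$$s=\zeta^{-\nu}\cdot\text{unit},\qquad V=\nu^2+\delta(\theta),\qquad\psi^2=\zeta^\kappa\big(f(\tau)+O(\zeta)\big).$$
Here $f\neq 0$, and $\delta$ is a power series in $\zeta$ without constant term.

Lemma \ref{square} gives $f''=\kappa^2f$. Letting $\zeta\to 0$ in the equation $Q=0$ we get
$$\Lambda_0:=\nu^2-V_0=\frac{f'^2-\kappa^2f^2}{4f^2}.$$
Since $V_0$ is not constant, we may translate $\tau$ so that
$$\Lambda_0=\frac{\kappa^2}{4\sinh^2\kappa\tau},$$
to be read as $1/(4\tau^2)$ if $\kappa=0$. In particular $\Lambda_0'^2=16\Lambda_0^3+4\kappa^2\Lambda_0^2$ and $\Lambda_0''=24\Lambda_0^2+4\kappa^2\Lambda_0$. For $\Lambda=\Lambda_0+\delta$ equation (\ref{liouville}) reads
$$(\delta''-\Lambda_0'')(\Lambda_0+\delta)-\delta'^2+\Lambda_0'^2=-8(\Lambda_0+\delta)^3.$$
This is a polynomial identity in $\Lambda_0$. Its linear and constant terms give
\begin{equation}\label{delta}
\delta'^2=4\kappa^2\delta^2-16\delta^3.
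\end{equation}

We claim that $\delta=0$. Otherwise the leading term of (\ref{delta}) shows that $\kappa$ is real and non-zero. After translating $\theta$ we have $\delta=-\kappa^2/(4\sinh^2\kappa\theta)$. Put $v=\cosh\kappa\theta$. Then $g=s/\sqrt{\sinh\kappa\theta}$ solves Legendre's equation
$$\big((v^2-1)\,g_v\big)_v=\big(\nu^2/\kappa^2-\tfrac14\big)\,g.$$
Since $V$ and $ds/s$ are meromorphic on $Y_t$, the function $g_v/g$ is algebraic in $v$. So no branch of $g$ has a logarithmic term at $v=\pm1$, where both exponents are zero. Hence $g$ is entire. As $v=\infty$ is a regular singularity, $g$ is a polynomial. For $\zeta\to 0$ it follows that $|s^2|$ is at least a positive multiple of $|\zeta|^{-|\kappa|}$. Then $z_\theta^2=c^{-1/2}s^2\psi^2$ stays away from zero. But $z_\theta$ has order $d_j/2>0$ at $Z_j$. This proves the claim.

We have shown $s_{\theta\theta}=\nu^2s$ and $\Lambda=\Lambda_0$. One solution of (\ref{AB}) is $A_{1,2}=e^{\kappa(\theta\pm\tau)}$ if $\kappa\neq 0$, and $A_{1,2}=\theta\pm\tau$ if $\kappa=0$. In terms of this solution there are constants $\gamma_0,\gamma_1$ with
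$$\psi^2=\frac{A_1-A_2}{(\gamma_0+\gamma_1A_1)(\gamma_0+\gamma_1A_2)}.$$
If $\kappa=0$, then $\psi^2$ is a power series in $e^\theta$, which forces $\gamma_1=0$. But by Lemma \ref{square} the function $\psi^2$ has a pole at a finite value of $\theta$. So $\kappa\neq 0$ and $\gamma_0\gamma_1\neq 0$. After translating $\theta$ we arrive at
$$\psi^2={\rm const}\cdot\frac{\sinh\kappa\tau}{\cosh\kappa\theta-\cosh\kappa\tau},$$
and this is (\ref{qformula}). Since $\psi_\tau/\psi$ is single-valued and meromorphic, so is $\cosh\kappa\theta$. By (\ref{qformula}) the same then holds for $s^2$.
\hfill$\Box$

\end{document}
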